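\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem*{thmi}{Theorem}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{num}[thm]{}
\numberwithin{equation}{thm}
\renewcommand\theequation{\thethm.\alph{equation}}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\nr}{\mathrm{nr}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\pts}{pt}
\newcommand{\ipar}[1]{\par\medskip\noindent\textit{#1}. --- }

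\title{Unramified symbols on very general hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E08, 14C25, 14F42, 11E81}
\keywords{unramified cohomology, zero-cycles, cycle modules, Pfister forms,
 Milnor operations}

\begin{document}

\begin{abstract}
We show that the unramified cohomology of a very general complex hypersurface
of dimension $N\geq3$ and degree at least $2\log_2(N+1)+5$ is not universally
trivial. Over a suitable extension of $\CC$, the hypersurface carries an
unramified symbol which takes different values at two rational points. The
same holds for very general quartic threefolds and fourfolds. Thus Galois
cohomology detects, on the smooth hypersurface itself, the failure of the
decomposition of the diagonal. The proof combines a norm theorem for Pfister
forms with a topological obstruction, built from Milnor operations, which can
be tested on a degeneration.
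\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\ipar{Universal invariants}
Let $X$ be a smooth projective variety over a field $k$. By a theorem of
Merkurjev \cite{Mer}, the degree $\CH_0(X_F)\to\ZZ$ is bijective for all
extensions $F/k$ if and only if every unramified element on $X$, in every
cycle module in the sense of Rost \cite{Ros}, is constant. The cycle module
which is used in practice is Galois cohomology. Following Auel,
Colliot-Th\'el\`ene and Parimala \cite{ACP}, the unramified cohomology of $X$
is called \emph{universally trivial} if all unramified Galois cohomology
classes on all the $X_F$ are constant. This follows from the universal
triviality of $\CH_0$. Whether it is strictly weaker is an open problem. For
complex surfaces with a rational decomposition of the diagonal the two
properties agree, by work of Kahn \cite{Kah}.

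\ipar{Hypersurfaces}
Very general Fano hypersurfaces are natural candidates for separating the two
properties. Many of them are not universally $\CH_0$-trivial. This was proved
by the degeneration method of Voisin \cite{Voi1}: by Colliot-Th\'el\`ene and
Pirutka \cite{CP} for quartic threefolds, by Totaro \cite{Tot} in degree at
least about $2N/3$, where $N$ is the dimension, and by Schreieder \cite{Sch1}
in degree at least $\log_2N+2$. In these proofs the Brauer class,
differential form or unramified class lives on a resolution of a singular
degeneration, and no class is produced on the smooth hypersurface. In low
degrees there is none: for a smooth Fano hypersurface of dimension at least
$5$, unramified cohomology is universally trivial in degrees at most $3$
(\emph{cf.} \cite[\S5]{CT}).

The question studied here is whether these hypersurfaces have any non-constant
unramified cohomology over any field. We know of no earlier class of this kind
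on a very general Fano hypersurface of dimension and degree at least $4$.

\begin{thmi}[\emph{cf.} \ref{thm:main}]
Let $X\subset\PP^{N+1}_\CC$ be a very general hypersurface of degree $d$, with
$N\geq3$ and $d\geq2\log_2(N+1)+5$. There exist an extension $F/\CC$, a symbol
$\alpha\in H^*_\nr(X_F,\ZZ/2)$ and points $x,y\in X(F)$ such that
$\alpha(x)\neq\alpha(y)$.
\end{thmi}

In infinitely many dimensions the bound can be roughly halved. In particular
the conclusion holds for quartics of dimension $3$ and $4$, and for sextics of
dimension $8$, $9$, $17$ and $18$.

\ipar{Norms and Pfister forms}
The symbol has the form $(f)\cup[\pi]$. Here $f$ is the generic section of the
square of a very ample line bundle, and $\pi$ is a Pfister form over $F$ which
splits along the divisor of $f$. The model is Mah\'e's separation of real
components by quadratic forms \cite{Mah}, where $\pi$ is a sum of squares.
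Anisotropic varieties can be mapped to anisotropic quadrics by the method of
Colliot-Th\'el\`ene and Levine \cite{CL}, and these to anisotropic Pfister
quadrics by results of Hoffmann and Izhboldin \cite{Hof,HI}. Vishik uses this
combination in \cite{Vis}. We need a refinement which keeps track of norms,
proved in \ref{prop:pfister}.

The resulting symbol separates $x$ from $y$ unless $x-y$ is, modulo $2$, a sum
of fixed loci of involutions on curves mapping to $X$. Such cycles are best
expressed on the Hilbert square $X^{[2]}$.\footnote{The Hilbert square was used
by Voisin \cite{Voi2}, in a different way, to study the diagonal of a cubic.}

\ipar{Milnor operations}
It remains to exclude this possibility when $x$ is the generic point. The
failure of the decomposition of the diagonal does not by itself exclude it. We
use a class $u$ in singular cohomology modulo $2$, of degree $2^{s+1}$, which
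is killed by the Milnor operations $Q_0,\dots,Q_{s-1}$ but not by $Q_s$. For
$s=0$ this is a form of the Artin--Mumford invariant \cite{AM}. An unstable
relation in the Steenrod algebra shows that fixed loci of involutions act
trivially on $Q_su$.\footnote{Steenrod operations as obstructions for cycles go
back to \cite{AH}. Their instability is used against Gysin images in
\cite{BeO}.} We find such a class on a degeneration of $X$, by applying
\emph{motivic} Milnor operations to an unramified symbol. The degeneration is a
modification of Schreieder's.

\ipar{Plan of the work}
Part~\ref{part:symbols} constructs unramified symbols, over any field of
characteristic zero. Part~\ref{part:top} introduces the topological obstruction
and shows that it can be tested on a special fibre. Part~\ref{part:hyp}
computes it for hypersurfaces.

\ipar{Perspective}
We do not prove that Galois cohomology suffices in Merkurjev's theorem for
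every variety. The method is specific to the prime $2$, and it gives no useful
bound on the degree of $\alpha$. In most dimensions our bound on $d$ exceeds
that of \cite{Sch1} by a factor of about two.

\section*{Notations}

All fields have characteristic zero. Galois, singular and motivic cohomology
have coefficients in $\ZZ/2$. The projective quadric of a quadratic form $q$ is
written $X_q$. The symbol of a Pfister form
$\pi=\bigotimes\langle1,-a_i\rangle$ is $[\pi]=(a_1)\cup\dots\cup(a_n)$. It
vanishes if and only if $\pi$ is isotropic \cite{OVV}. For the basic properties
of Pfister forms we refer to \cite{EKM}.

Let $X$ be smooth, projective and geometrically connected over $k$. We say that
$X$ \emph{has a separating symbol} if there are an extension $F/k$, a symbol
$\alpha\in H^*(F(X))$ unramified on $X_F$, and points $x,y\in X(F)$ with
$\alpha(x)\neq\alpha(y)$. Such a class is not constant. It remains non-constant
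with $\QQ/\ZZ$-coefficients, since $H^r(F)\to H^r(F,\QQ/\ZZ(r-1))$ is injective
by \cite{V1}.

\part{Zero-cycles and symbols}\label{part:symbols}

\section{Linear systems and pairs of points}

\subsection{Recollections on norms}

\begin{num}\label{num:norms}
For a projective scheme $D$ over a field $K$, let $\Nm(D)\subset K^\times$ be
the subgroup generated by the squares and by the norms from the residue fields
of the closed points of $D$. It is all of $K^\times$ if $D$ has a rational
point. We use three facts.
\begin{enumerate}
\item[(a)] If $K'/K$ is finite, the norm sends $\Nm(D_{K'})$ into $\Nm(D)$.
\item[(b)] If $F/K$ is purely transcendental, then
 $\Nm(D_F)\cap K^\times=\Nm(D)$.
\item[(c)] A product of two nonzero values of a quadratic form $q$ lies in
 $\Nm(X_q)$.
\end{enumerate}
The first is clear. For (b) we may take $F=K(t)$. The tame symbol
$a\mapsto\partial_{t=0}\{t,a\}$ retracts $F^\times$ onto $K^\times$. It sends a
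norm from a finite extension $E/F$ to a product of norms from the residue
fields of the places of $E$ above $t=0$. If $D$ has an $E$-point, it has a
point over each of these fields. For (c), let $v,v'$ be independent vectors
with nonzero values. The algebra $K[s]/(q(sv'-v))$ defines a subscheme of
$X_q$, and the norm of $s$ is $q(v)/q(v')$.
\end{num}

\begin{num}
For a scheme $S$ of finite type over $K$, let $C_i(S,j)$ be the sum of the
groups $K^M_j(\kappa(x))$ over the points $x$ of dimension $i$. Rost's
differential $\partial:C_i(S,j)\to C_{i-1}(S,j-1)$ commutes with flat pullback
and proper pushforward. Pullback to a vector bundle is a quasi-isomorphism
\cite[4.6, 8.6]{Ros}. We write $Z_i(S)=C_i(S,0)$.
\end{num}

\subsection{The universal divisor}

\begin{num}\label{num:setup}
Let $Y$ be a smooth projective $K$-variety, $L$ a line bundle, and
$V\subset H^0(Y,L^{\otimes2})$ a subspace of dimension $r\geq1$. Let $B$ be the
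base locus of $V$ and $U=Y-B$. Let $A$ be the affine space of $V$, with function
field $F$. The generic section is written $f$, and its divisor $H\subset Y_F$.
The universal divisor $\cH\subset Y\times A$ has projections
\[
 Y\xleftarrow{\ e\ }\cH\xrightarrow{\ p\ }A,
\]
and $\cH_U\to U$ is a vector bundle of rank $r-1$.

For a closed point $y$ of $U$, let $f(y)\in F^\times/F^{\times2}$ be the norm of
the value of $f/s^2$ at $y$, where $s$ is a local generator of $L$. We extend
this multiplicatively to $z\in Z_0(U)$. Then
$\operatorname{div}f(z)\equiv p_*e^*z$ modulo $2$. The group $\Nm(H)$ is
generated by the squares and the elements $p_*u$ with $u\in C_r(\cH,1)$.
\end{num}

\begin{lm}\label{lm:theta}
There is a homomorphism $\Theta:Z_{r-1}(\cH)\to F^\times/\Nm(B_F)$, trivial on
cycles supported in $B\times A$, such that
\[
 \Theta(e^*z)=f(z)\ \text{ for }z\in Z_0(U),\qquad
 \Theta(\partial u)=p_*u\ \text{ for }u\in C_r(\cH,1).
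\]
\end{lm}
\begin{proof}
For $u\in C_r(\cH_U,1)$, let $n(u)$ be the product of the norms to $F$ of the
components of $u$ which dominate $A$. For $u\in C_r(\cH,1)$ we have
$p_*u\equiv n(u|_{\cH_U})$ modulo $\Nm(B_F)$. Every $(r-1)$-cycle on $\cH_U$ has
the form $e^*z+\partial u$. So it suffices to prove that $\partial u=e^*z$ on
$\cH_U$ implies $n(u)\equiv f(z)$.

By homotopy invariance, $u=e^*u_0+\partial w$ with $u_0\in C_1(U,1)$,
$\partial u_0=z$ and $w\in C_{r+1}(\cH_U,2)$. Only the components of $w$
dominating $A$ contribute to $n(\partial w)$. They are carried by curves in
$H-B_F$. Weil reciprocity on their smooth completions gives
$n(\partial w)\in\Nm(B_F)$, as the missing places are centred on $B_F$.

Let $(C,h)$ be a component of $u_0$. Choose a rational section $s$ of $L|_C$
which is a generator at the zeros and poles of $h$ on the normalization. Apply
Weil reciprocity to $\{f/s^2,h\}$ on the smooth completion of $C_F$. The places
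centred on $B_F$ contribute to $\Nm(B_F)$, and the other zeros and poles of $s$
contribute squares. What remains is $n(e^*(C,h))\equiv f(\partial(C,h))$.
\end{proof}

\subsection{Pairs of points}

\begin{num}\label{num:rho}
Let $Y$ be any projective $K$-scheme, and $Y^{[2]}$ its Hilbert scheme of
subschemes of length two. The universal subscheme $\cZ$ has projections
$\nu:\cZ\to Y^{[2]}$ and $g:\cZ\to Y$. Write
$\nu_*\cO_\cZ=\cO\oplus\mathcal L^{-1}$, the second summand being the kernel of
the trace, and put $\delta=c_1(\mathcal L)$. We define
\[
 \rho:\CH_1(Y^{[2]})\to\CH_0(Y)/2,\qquad \rho(C)=g_*\nu^*(\delta\cap C).
\]
The bundle $\nu^*\mathcal L$ has a tautological section. Its zero scheme $R$ is
supported on the non-reduced fibres of $\nu$. If $Y$ is smooth, then so is
$Y^{[2]}$, and $\cZ$ is the blow-up of the diagonal of $Y\times Y$. In that case
$R$ is both the exceptional divisor and the ramification divisor of $\nu$.

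In the situation of \ref{num:setup}, let $\cH^{[2]}\subset Y^{[2]}\times A$
parametrize a subscheme together with a section vanishing on it. Pullback to
the universal subscheme, followed by pushforward to $\cH$, gives maps
\[
 \pts:C_i(\cH^{[2]},j)\to C_i(\cH,j)
\]
which commute with $\partial$.
\end{num}

\begin{lm}\label{lm:pairs}
Let $W\in Z_{r-1}(\cH)$ be such that $p_*W$ is divisible by $2$. Then
$W\equiv\pts(W_2)$ modulo $2$ for some $W_2\in Z_{r-1}(\cH^{[2]})$.
\end{lm}
\begin{proof}
We may assume that $W$ has coefficients $1$, and by additivity that one of two
cases holds.

In the first case, all components of $W$ dominate the same prime divisor of $A$.
Let $E$ be its function field and $T$ the generic fibre of $W$ over it.

In the second case, $W$ is integral and $\dim p(W)<r-1$. Then $K(W)$ is
transcendental over $K(p(W))$. Replacing one element of a transcendence basis by
its square, we get an intermediate field $E$ with $[K(W):E]$ finite and even. Let
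$T=\Spec K(W)$.

In both cases $E$ has transcendence degree $r-1$ over $K$, and $T$ is a closed
subscheme of $\cH\times_A\Spec E$, \'etale of even degree $m$ over $E$, whose
cycle in $\cH$ is $W$. The finite \'etale $E$-scheme of unordered pairs of
distinct points of $T$ maps to $\cH^{[2]}$. Let $W_2$ be its cycle. Each
geometric point of $T$ belongs to $m-1$ pairs, so $\pts(W_2)=(m-1)W$.
\end{proof}

\begin{prop}\label{prop:ram}
In \ref{num:setup}, suppose that $L$ is very ample and $V=H^0(Y,L^{\otimes2})$.
If a zero-cycle $z$ satisfies $f(z)\in\Nm(H)$, then its class in $\CH_0(Y)/2$
lies in the image of $\rho$.
\end{prop}
\begin{proof}
Write $f(z)=p_*u$ up to a square. The cycle $e^*z-\partial u$ has even
pushforward, so it is congruent to some $\pts(W_2)$. Every subscheme of length
two imposes two conditions on $V$. Hence $\cH^{[2]}$ is a vector bundle of rank
$r-2$ over $Y^{[2]}$, and $W_2$ is rationally equivalent to the pullback of a
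class $C\in\CH_1(Y^{[2]})$.

On $\cZ$, the bundle $\nu^*\cH^{[2]}$ is a subbundle of $g^*\cH$. The quotient is
$g'^*L^{\otimes2}(-R)$, where $g'$ is the other projection to $Y$. Its first
Chern class is $\nu^*\delta$ modulo $2$. Therefore $e^*z=e^*\rho(C)$ in
$\CH_{r-1}(\cH)/2$, and $e^*$ is an isomorphism.
\end{proof}

\section{Pfister forms}

\subsection{Norm groups of generic quadrics}

A symmetric tensor $\varphi$ of rank two is nondegenerate on a plane. It
therefore has a determinant $\det\varphi$, defined up to squares.

\begin{lm}\label{lm:generic}
Let $V$ be a nonzero space of quadratic forms on a $K$-vector space $M$, with
base locus $B\subset\PP(M)$ and generic member $H$. Assume the following.
\begin{enumerate}
\item[$(*)$] For every finite extension $K'/K$ and every
 $\varphi\in\mathrm{Sym}^2M_{K'}$ of rank two which is orthogonal to $V$, we
 have $-\det\varphi\in\Nm(B_{K'})$.
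\end{enumerate}
Then $\Nm(H)\cap K^\times\subset\Nm(B)$.
\end{lm}
\begin{proof}
Add a coordinate $t$ to $M$, and add to $V$ all products of $t$ with a linear
form. This changes neither $B$ nor the tensors orthogonal to $V$. The old generic
quadric becomes a hyperplane section of the new one. So it suffices to treat the
new system, to which we apply \ref{num:setup} with $Y=\PP(M)$. Note that $B$ now
has codimension at least two.

Let $a\in\Nm(H)\cap K^\times$, and write $a=p_*u$ up to a square. Then
$p_*\partial u$ is even. By \ref{lm:theta} and \ref{lm:pairs}, the class of $a$
modulo $\Nm(B_F)$ lies in the image of $\Theta\circ\pts$. In view of
\ref{num:norms}(b), it is enough to prove that $\Theta\circ\pts$ is trivial.

For $u_2\in C_r(\cH^{[2]},1)$, the element $p_*\pts(u_2)$ is a square. Thus
$\Theta\circ\pts$ factors through $\CH_{r-1}(\cH^{[2]})$. Let $Y_j\subset Y^{[2]}$
be the locus of subschemes which impose exactly $j$ conditions on $V$. Over $Y_j$
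the scheme $\cH^{[2]}$ is a vector bundle of rank $r-j$. So this stratum
contributes $\CH_{j-1}(Y_j)$ to the localization sequences, and only $j=1,2$
matter.

\smallskip\noindent\emph{The stratum $Y_1$.}
A closed point of $Y_1$ is a subscheme $T\subset Y_{K'}$. Its image under
$\Theta\circ\pts$ is the norm from $K'F$ to $F$ of $f([T]|_U)$. If $T$ is not
reduced, this is a square. If $T$ is reduced and meets $B$, then $B$ has a
$K'$-point, since $T\not\subset B$, and the norm lies in $\Nm(B_F)$.

Otherwise $T=\Spec E$ is \'etale and disjoint from $B$. Represent it by a vector
$y\in M\otimes E$. The values $q(y)$, $q\in V$, span a line $K'c$ with
$c\in E^\times$, and $f([T])$ is the class of $N_{E/K'}(c)$. Let
$\iota\in E^\times$ have trace zero. The tensor
$\varphi=\Tr_{E/K'}(\iota c^{-1}y^2)$ has rank two and is orthogonal to $V$.
Moreover $-\det\varphi=N_{E/K'}(c)$ up to squares. We conclude by $(*)$ and
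\ref{num:norms}(a).

\smallskip\noindent\emph{The stratum $Y_2$.}
Fix a rational point $y_0$ with $t(y_0)\neq0$. For a line $\ell$ disjoint from
$B$, consider the curve $C_\ell=\{y_0+y:y\in\ell\}$ in $Y^{[2]}$. It lies in
$Y_2$. Indeed, multiples of $t$ impose two conditions when $t(y)\neq0$. When
$t(y)=0$, we use $t^2$ and a form in $V$ which does not vanish at $y$.

The scheme $Y^{[2]}$ is a $\PP^2$-bundle over the Grassmannian of lines. If
$y_0\in\ell$, then $C_\ell$ is a line in a fibre. If $y_0\notin\ell$, it maps
isomorphically to a line in the Grassmannian. Hence these curves generate
$\CH_1(Y^{[2]})$, and also its quotient $\CH_1(Y_2)$.

Let $u$ be the function $q\mapsto q(y_0)$ on the vector bundle $e^{-1}(\ell)$.
This variety has degree two over $A$, so $p_*u$ is a square. Let $W$ be the
component of $\partial u$ which dominates $\ell$, and let $W_2$ be the preimage
of $C_\ell$ in $\cH^{[2]}$. If $y_0\notin\ell$, then
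\[
 \partial u=W,\qquad \pts(W_2)=W+2e^*y_0 .
\]
If $y_0\in\ell$, then $\partial u=W+e^*y_0=\pts(W_2)$. In both cases
$\Theta(\pts(W_2))=1$.
\end{proof}

\begin{lm}\label{lm:veronese}
Let $D$ be a projective $K$-scheme. There are a purely transcendental extension
$F/K$, a quadratic form $q$ over $F$ and a morphism $D_F\to X_q$, such that
$\Nm(X_q)\cap K^\times\subset\Nm(D)$.
\end{lm}
\begin{proof}
Embed $D$ in a projective space of positive dimension, with ideal $I$ generated
in degrees at most $b$, where $b\geq2$. Let $M$ be the dual of the space of forms
of degree $b$. Let $V$ consist of the quadratic forms on $M$ whose pullback under
the Veronese map lies in $I_{2b}$. A tensor orthogonal to $V$ is then a
functional $\varphi$ on forms of degree $2b$ which kills $I_{2b}$, viewed as the
bilinear form $\varphi(hh')$.

Suppose that $\varphi$, defined over an extension $K'$, has rank one or two. Let
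$J\supset I$ be its apolar ideal. The Hilbert function $(h_i)$ of the quotient by
$J$ satisfies $h_i=h_{2b-i}$ and $h_b\leq2\leq b$. By Macaulay's bound it does not
increase from degree $b$ on. So $1\leq h_1\leq\dots\leq h_b\leq2$. If $h_1=1$, all
these numbers are $1$, and $J_1$ defines a point $T$. If $h_1=2$, they are all
$2$, and $J_1,J_2$ define a subscheme $T$ of length two on a line. In both cases
$J$ agrees with the ideal of $T$ in degrees less than $2b$. Hence
$T\subset D_{K'}$, and $\varphi$ factors through restriction to $T$.

The case of rank one shows that the base locus of $V$ has the same points as $D$.
In rank two, either $T$ has a rational point, or $T=\Spec E$ for a quadratic
extension $E/K'$. In the latter case $\varphi$ is a form
$\Tr_{E/K'}\langle\lambda\rangle$, and $-\det\varphi=N_{E/K'}(\lambda\iota)$ with
$\iota$ of trace zero. So $(*)$ holds, and \ref{lm:generic} applies.
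\end{proof}

\begin{lm}\label{lm:amalgam}
Let $q_1=q_0\perp q_1'$ and $q_2=q_0\perp q_2'$ be nondegenerate forms over $K$,
with $\dim q_0>0$. Over a purely transcendental extension, there is a form $q$ of
dimension $\dim q_1+\dim q_2-\dim q_0$ which contains $q_1$ and $q_2$, and such
that
\[
 \Nm(X_q)\cap K^\times\subset\Nm(X_{q_1})\cdot\Nm(X_{q_2}).
\]
\end{lm}
\begin{proof}
Let $\bar q=q_0\perp q_1'\perp q_2'$ on $M=M_0\oplus M_1\oplus M_2$. Let $V$ be
spanned by $\bar q$ and the products $l_1l_2$ with $l_i\in M_i^\vee$. Its base
locus is $B=X_{q_1}\cup X_{q_2}$. We take for $q$ the generic member, divided by
the coefficient of $\bar q$. It remains to check $(*)$.

Let $\varphi$ be as in $(*)$, supported on a plane $\Pi$. If the form $\varphi$ on
$\Pi^\vee$ is isotropic, then $-\det\varphi$ is a square. Otherwise, the images of
$M_1^\vee$ and $M_2^\vee$ in $\Pi^\vee$ are orthogonal subspaces of an anisotropic
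plane. So they are spanned by disjoint subsets of an orthogonal basis. In the dual
basis $\varphi=b_1v_1^2+b_2v_2^2$, where each $v_j$ lies in $M_0\oplus M_1$ or in
$M_0\oplus M_2$.

We have $b_1\bar q(v_1)+b_2\bar q(v_2)=0$. If $\bar q(v_1)=0$, then $B$ has a
$K'$-point. If not, $-\det\varphi$ equals $\bar q(v_1)\bar q(v_2)$ up to a square.
Choose an anisotropic vector $v_0\in M_0$. By \ref{num:norms}(c), each
$\bar q(v_j)\bar q(v_0)$ lies in $\Nm(B_{K'})$.
\end{proof}

\subsection{Construction of the symbol}

\begin{prop}\label{prop:pfister}
Let $D$ be a projective $K$-scheme and $a\in K^\times-\Nm(D)$. There are an
extension $F/K$, a Pfister form $\pi$ over $F$ and a morphism $D_F\to X_\pi$, such
that $(a)\cup[\pi]\neq0$.
\end{prop}
\begin{proof}
By \ref{lm:veronese}, after extending the field we have a morphism $D\to X_q$ with
$a\notin\Nm(X_q)$. This condition forces $q$ to be anisotropic. After scaling, $q$
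contains the Pfister form $\pi=\langle1\rangle$.

We show how to lower $\dim q-\dim\pi$ while keeping these properties. If this
number is positive, choose a subform $q_0=\pi\perp\langle c\rangle$ of $q$. It is
a neighbour of the Pfister form $\pi'=\pi\otimes\langle1,c\rangle$. So $q_0$ is
isotropic over every field over which $\pi'$ is, and
$\Nm(X_{\pi'})\subset\Nm(X_q)$. Apply \ref{lm:amalgam} to $q$ and $\pi'$ along
$q_0$. We obtain a form $q'$ containing $q$ and $\pi'$, with $a\notin\Nm(X_{q'})$
and
\[
 \dim q'-\dim\pi'=\dim q-\dim\pi-1 .
\]

We may therefore assume $q=\pi$. By \ref{num:norms}(c), the element $a$ is not a
value of $\pi$. The nonzero values of $\pi$ form a group, so
$\pi\otimes\langle1,-a\rangle$ is anisotropic.
\end{proof}

\begin{prop}\label{prop:separate}
Let $X$ be a smooth projective geometrically connected $K$-variety, and
$x,y\in X(K)$. If the class of $x-y$ in $\CH_0(X)/2$ is not in the image of
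$\rho$, then $X$ has a separating symbol.
\end{prop}
\begin{proof}
Take $f$ and $H$ as in \ref{prop:ram}. Then $a=f(x-y)$ is not in $\Nm(H)$. Apply
\ref{prop:pfister} to $H$ and $a$, and put $\alpha=(f/s^2)\cup[\pi]$, where $s$ is
any nonzero rational section of $L$. The class $\alpha$ can only have residues
along components of $H$, and there $\pi$ is isotropic. So $\alpha$ is unramified,
and $\alpha(x)-\alpha(y)=(a)\cup[\pi]\neq0$.
\end{proof}

\part{Milnor operations and degenerations}\label{part:top}

\section{A topological obstruction}

\subsection{Recollections on Milnor operations}

\begin{num}
The Milnor operation $Q_j$ on singular cohomology is a derivation of degree
$2^{j+1}-1$. It sends a class $x$ of degree one to $x^{2^{j+1}}$. It kills the
Thom class of a complex vector bundle. Consequently it commutes with Gysin maps
between smooth projective complex varieties, kills algebraic classes, and commutes
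with algebraic correspondences.
\end{num}

\begin{lm}\label{lm:steenrod}
Let $s\geq0$, and let $v$ be a class with $Q_jv=0$ for all $j<s$.
\begin{enumerate}
\item[(i)] If $\deg v\leq2^{s+1}-2$, then $Q_sv=0$.
\item[(ii)] If $\deg v=2^{s+1}$, then $\Sq^2Q_sv=0$ when $s>0$, and
 $\Sq^2Q_0v=Q_1v$ when $s=0$.
\end{enumerate}
\end{lm}
\begin{proof}
With the convention that negative squares vanish, one has
\begin{equation}\label{eq:odd}
 \Sq^{2m+1}=\sum_{j\geq0}\Sq^{2m+2-2^{j+1}}Q_j .
\end{equation}
To see this, put $\Sq_t=\sum t^i\Sq^i$. Both $\frac{d}{dt}\Sq_t$ and
$\Sq_t\circ\sum_jt^{2^{j+1}-2}Q_j$ are derivations along the ring homomorphism
$\Sq_t$. On a class $x$ of degree one they take the values $x^2$ and
$\sum_jt^{2^{j+1}-2}(x+tx^2)^{2^{j+1}}=x^2$. So they agree on products of real
projective spaces, which detect the Steenrod algebra.

Now $\Sq^iv=0$ for $i>\deg v$. Apply \eqref{eq:odd} with $2m+1=2^{s+1}-1$ to get
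(i), and with $2m+1=2^{s+1}+1$ to get (ii).
\end{proof}

\subsection{Definition and main property}

\begin{df}\label{df:obstructed}
A smooth connected complex variety $U$ is \emph{obstructed} if there are a smooth
projective compactification $Y$, whose boundary is a union of smooth divisors
$E_i$, an integer $s\geq0$ and a class $u\in H^{2^{s+1}}(Y)$, such that
\[
 Q_ju=0\ \text{ for }j<s,\qquad Q_su\neq0,\qquad
 (Q_su)|_{E_i}=0\ \text{ for all }i .
\]
\end{df}

\begin{prop}\label{prop:obstruction}
With this notation, put $K=\CC(U)$. Let $\eta\in U(K)$ be the generic point and
$x_0\in U(\CC)$. Then $\eta-x_0\in\CH_0(U_K)/2$ is not the restriction of a class
$\rho(C)$ with $C\in\CH_1(Y_K^{[2]})$.
\end{prop}
\begin{proof}
Suppose that it is. By the localization sequence, and by spreading out over $Y$,
we get an equality in $\CH_*(Y\times Y)/2$:
\[
 \Delta=Y\times x_0+(1\times g)_*(1\times\nu)^*(\delta\cap\Gamma)
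 +\Gamma_1+\Gamma_2 .
\]
Here $\Gamma$ is a cycle on $Y\times Y^{[2]}$, the cycle $\Gamma_1$ is supported on
$\bigcup Y\times E_i$, and no component of $\Gamma_2$ dominates the first factor.
Let both sides act on $\xi=Q_su$, from the second factor to the first. The terms
$Y\times x_0$ and $\Gamma_1$ kill $\xi$, so
\[
 \xi=\Gamma^*(\delta\cup\nu_*g^*\xi)+\Gamma_2^*\xi .
\]
We show that both terms on the right vanish.

Consider a component of $\Gamma_2$. Let $i:D\to Y$ be a resolution of its image in
the first factor, of codimension $c\geq1$. The component lifts birationally to a
cycle $\Gamma'$ on $D\times Y$, and it sends $\xi$ to $i_*Q_s(\Gamma'^*u)$. The
class $\Gamma'^*u$ has degree $2^{s+1}-2c$ and is killed by the $Q_j$ with $j<s$.
By \ref{lm:steenrod}(i), it is killed by $Q_s$. Thus $\Gamma_2^*\xi=0$.

The virtual normal bundle of $\nu$ has first Chern class $R=\nu^*\delta$. Wu's
formula therefore gives, for any class $w$ on $\cZ$,
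\[
 \delta\cup\nu_*w=\Sq^2\nu_*w+\nu_*\Sq^2w .
\]
For $w=g^*\xi$, the right-hand side is
$\Sq^2Q_s(\nu_*g^*u)+\nu_*\Sq^2Q_s(g^*u)$. Lemma \ref{lm:steenrod}(ii) applies to
both $g^*u$ and $\nu_*g^*u$. If $s>0$, both summands are zero. If $s=0$, both are
equal to $Q_1\nu_*g^*u$. Hence $\xi=0$, a contradiction.
\end{proof}

\section{Specialization}

\begin{lm}\label{lm:local}
Let $U$ be an open subscheme of two projective $K$-schemes $X_0$ and $Y$. The
images of $\rho$ for $X_0$ and for $Y$ have the same restriction to $\CH_0(U)/2$.
\end{lm}
\begin{proof}
Let $C\to X_0^{[2]}$ be the normalization of an integral curve. It gives a family
$\cZ_C\to C$ of subschemes of length two. If the generic member is not reduced,
then $[\cZ_C]$ is divisible by $2$ and $\rho(C)=0$.

Otherwise $\rho(C)$ is represented by $g_*[R_C]$, where $R_C$ is the zero scheme of
the tautological section of \ref{num:rho}. A point of $R_C$ lies in a fibre
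supported at a single point. If it maps to $U$, that whole fibre lies in $U$. So
the restriction of $g_*[R_C]$ to $U$ depends only on the family over the preimage
$C^\circ\subset C$ of $U^{[2]}$. It is zero if $C^\circ$ is empty.

If $C^\circ$ is not empty, the map $C^\circ\to U^{[2]}$ extends to
$C\to Y^{[2]}$. By separatedness, the preimage of $U^{[2]}$ is again $C^\circ$.
So the two classes $\rho(C)$ agree on $U$. The roles of $X_0$ and $Y$ are
symmetric.
\end{proof}

\begin{thm}\label{thm:special}
Let $\cX$ be a flat projective scheme over $\CC[[t]]$, with smooth geometrically
connected generic fibre. Suppose that the special fibre $X_0$ has an open
subscheme $U$ which is smooth, connected and obstructed. Then the geometric
generic fibre has a separating symbol.
\end{thm}
\begin{proof}
Choose $x_0\in U(\CC)$. By Hensel's lemma it lifts to a section $x$ of $\cX$. Let
$\tilde\eta$ be the generic point of the generic fibre, regarded as a rational
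point over the function field.

Suppose there is no separating symbol. By \ref{prop:separate}, we have
$\tilde\eta-x=\rho(C)$ over the function field of the geometric generic fibre.
After adjoining a root of $t$, which does not change $X_0$, this relation holds
over the function field of $\cX$.

That field is the fraction field of the local ring $\cO$ of $\cX$ at the generic
point of $U$. This ring is a discrete valuation ring with residue field
$K=\CC(U)$. The $\cO$-points $\tilde\eta$ and $x$ specialize to $\eta$ and $x_0$.
Specialization of Chow groups over $\cO$ commutes with flat pullback, proper
pushforward and Chern classes \cite[\S20.3]{Ful}. We apply it to $\cX_\cO$, to its
relative Hilbert square and to the universal subscheme. It follows that
$\eta-x_0$ lies in the image of $\rho$ for $(X_0)_K$. By \ref{lm:local}, this
contradicts \ref{prop:obstruction}.
\end{proof}

\part{Hypersurfaces}\label{part:hyp}

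\section{From unramified classes to obstructions}

\begin{num}\label{num:motivic}
We work over $\CC$. Let $\mathbf H$ be the motivic cohomology spectrum modulo $2$,
and $\tau\in H^{0,1}(\CC)$ the generator. This class lifts to the $2$-complete
motivic sphere \cite{HKO}. So the cofibre $\mathbf H/\tau$ is a smash product
$\mathbf H\wedge C\tau$, and the motivic Steenrod algebra acts on it through the
first factor.

Write $\bar H^{a,b}$ for the theory it represents. There is an exact sequence
\begin{equation}\label{eq:tau}
 H^{a,b-1}(Y)\xrightarrow{\ \tau\ }H^{a,b}(Y)\to\bar H^{a,b}(Y)\to H^{a+1,b-1}(Y).
\end{equation}
The reduction map commutes with the motivic Milnor operations. These have
bidegrees $(2^{j+1}-1,2^j-1)$, commute with each other and have square zero
\cite{V2}. They realize to the topological ones \cite[\S3.4]{V3}.

Let $Y$ be smooth and connected. By the Milnor conjecture \cite{V1}, we have
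$H^{n,n}(Y)=H^n(Y)$, and $\mathbf H/\tau$ is the homotopy module whose cycle module
is Galois cohomology. Its cohomology is computed by Rost's complex, compatibly with
pullbacks \cite[\S3]{Deg}. In particular $\bar H^{n,n}(Y)$ is the group of classes
in $H^n(\CC(Y))$ which are unramified on $Y$.

Finally, $H^{2b+1,b}(Y)=0$ for all $b$. So \eqref{eq:tau} shows that reduction is
\emph{surjective} in bidegrees $(2b-2,b)$ and \emph{injective} in bidegrees
$(2b-1,b)$.
\end{num}

\begin{prop}\label{prop:motivic}
Let $U$ be a smooth connected quasi-projective complex variety, $n\geq2$, and
$\beta\in H^n(\CC(U))$ a class unramified on $U$. Assume:
\begin{enumerate}
\item[(i)] $\beta$ vanishes over the henselization at every divisorial valuation
 which has no centre on $U$;
\item[(ii)] there are a smooth connected variety $T$, a dominant rational map
 $T\dashrightarrow U$ and a class $\gamma\in H^n(T)$, equal to $\beta$ over
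 $\CC(T)$, such that $Q_{n-2}\cdots Q_0\gamma\neq0$.
\end{enumerate}
Then $U$ is obstructed.
\end{prop}
\begin{proof}
Choose a smooth projective compactification $Y$ with simple normal crossing
boundary $\bigcup E_i$. By (i), we have $\beta\in\bar H^{n,n}(Y)$ and
$\beta|_{E_i}=0$. Put $s=n-2$. The class $Q_{s-1}\cdots Q_0\beta$ has bidegree
$(2^{s+1},2^s+1)$. By \ref{num:motivic}, it lifts to a motivic cohomology class
$u$.

Each $Q_ju$ has a bidegree of the form $(2b-1,b)$. So it is determined by its
reduction, and the same holds after pullback to any smooth variety. It follows
that $Q_ju=0$ for $j<s$, and that $(Q_su)|_{E_i}=0$.

Choose a proper birational morphism $T'\to T$, with $T'$ smooth, such that $T'$
maps to $Y$. The pullback of $\beta$ to $T'$ is the reduction of that of $\gamma$,
as the two agree at the generic point. Hence $Q_su$ and $Q_s\cdots Q_0\gamma$ have
the same pullback to $T'$. Since $H^*(T)\to H^*(T')$ is injective, $Q_su$ has
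nonzero topological realization. The realization of $u$ thus satisfies
\ref{df:obstructed}.
\end{proof}

\section{A singular hypersurface}

\subsection{The equation}

\begin{num}\label{num:equation}
Fix $n\geq2$, and put $m=\lceil n/2\rceil+1$, so that $2m\geq n+2$. For
$I\subset\{1,\dots,n\}$, write $x^I=\prod_{i\in I}x_i$. The $x^I$ are the
coefficients of a Pfister form $\pi$ over $\CC(x)=\CC(x_1,\dots,x_n)$, with symbol
$\beta=(x_1)\cup\dots\cup(x_n)$. Set
\[
 \phi=1+x_1^m+\dots+x_n^m,\qquad \psi=\phi^2-x_1\cdots x_n\,l ,
\]
where $l$ is a general polynomial of degree one in the $x_i$. Let $\sigma$ be one
of the following:
\begin{enumerate}
\item[(a)] $\sigma=\sum_{J\in S}x^Jy_J'^{\,2}$, where $S$ is a set of subsets of
 $\{1,\dots,n\}$, possibly empty, and the $y'_J$ are new variables;
\item[(b)] $\sigma=y'$, a single new variable.
\end{enumerate}
With further variables $y_I$, consider
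\begin{equation}\label{eq:P}
 P=\psi+x_1\sigma^2+\sum_{I\neq\emptyset,\{1\}}x^Iy_I^2 .
\end{equation}
Let $U$ be the affine scheme defined by $P=0$ and $x_1\cdots x_n\psi\neq0$. The
polynomial $P-\psi$ is weighted homogeneous of positive degree in the variables
$y,y'$. By Euler's identity, $U$ is smooth.

Case (b) is essentially Schreieder's quadric bundle \cite{Sch1}. The substitution
(a) serves to reach all dimensions. The next lemma follows his arguments
(\emph{cf.} also \cite{Sch2}). The irreducibility of $U$ is checked in
\ref{num:cover}.
\end{num}

\begin{lm}\label{lm:boundary}
The class $\beta$ satisfies condition \ref{prop:motivic}(i).
\end{lm}
\begin{proof}
Let $v$ be a divisorial valuation of $\CC(U)$ with no centre on $U$.

Suppose first that $v$ is trivial on $\CC(x)$. Then one of the variables $y,y'$ has
a pole. If one of the $y_I$ or $\sigma$ has a pole, divide \eqref{eq:P} by the
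square of one with the highest pole. This shows that $\pi$ is isotropic over the
residue field. Otherwise we are in case (a), and some $y'_J$ has a pole while
$\sigma$ has none. The same argument, applied to $\sigma$, gives the same
conclusion. So $\beta$ vanishes over the residue field, hence over the
henselization.

Suppose now that $v$ is nontrivial on $\CC(x)$. Its centre is a non-generic point
$z$ of $\PP^n$, lying on exactly $c$ of the $n+1$ coordinate hyperplanes. Since
$-1$ is a square, $\beta$ is the symbol of the affine coordinates of any standard
chart. In a chart containing $z$, it is thus a multiple of a symbol of $n-c$ units
at $z$. If $\kappa(z)$ has transcendence degree less than $n-c$, that symbol
vanishes over $\kappa(z)$ for reasons of cohomological dimension. It then vanishes
over the henselization.

The remaining possibility is that $c\geq1$ and $z$ is the generic point of a
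coordinate subspace. In homogeneous coordinates,
\[
 \psi/\phi^2=1-x_0^{2m-n-1}x_1\cdots x_n\,l/(x_0^m+\dots+x_n^m)^2 .
\]
This function takes the value $1$ at $z$. So $\psi$ is a nonzero square in the
henselization, and \eqref{eq:P} shows that $\pi$ is isotropic there.
\end{proof}

\subsection{A highly connected cover}

\begin{num}\label{num:cover}
Substitute $x_i=w_i^2$ and $z_I=w^Iy_I$, and in case (a) also $z'_J=w^Jy'_J$. Then
$\sigma$ becomes $\sum z_J'^{\,2}$ or $y'$, and the equation becomes
\begin{equation}\label{eq:cover}
 \sum_{I\neq\emptyset,\{1\}}z_I^2+h=0,\qquad
 h=\phi(w^2)^2+w_1^2\sigma^2-(w_1\cdots w_n)^2\,l(w^2).
\end{equation}
The polynomial $h$ is irreducible by Bertini's theorem. Indeed, it is a general
member of the linear system spanned by $\phi(w^2)^2+w_1^2\sigma^2$, by
$(w_1\cdots w_n)^2$ and by the $(w_1\cdots w_n)^2w_i^2$. This system has no fixed
component, and its image has dimension at least $n\geq2$.

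Hence \eqref{eq:cover} defines an integral affine variety. Let $W$ be its smooth
locus. The group $G=\{\pm1\}^n$ acts on $W$: it changes the signs of the $w_i$, it
acts on $z_I$ and $z'_J$ as on $w^I$ and $w^J$, and it fixes $y'$ in case (b). A
dense open subset of $W$ is a $G$-torsor over $U$. In particular $U$ is connected.
\end{num}

\begin{lm}\label{lm:connected}
The reduced cohomology $\tilde H^j(W)$ vanishes for $j\leq2^n-2$.
\end{lm}
\begin{proof}
Put $k=2^{n-1}-1$. After a linear change of the $2k$ variables $z_I$, the equation
reads $a_1b_1+\dots+a_kb_k+h=0$. Let $Z\subset W$ be the fibre over the origin of
the map $a:W\to\Aff^k$.

The complement $W-Z$ is an affine bundle over the product of $\Aff^k-0$ with an
affine space. So $a$ identifies its cohomology with that of the sphere $S^{2k-1}$.
The scheme $Z$ is a dense open subscheme of $\Aff^k\times\{h=0\}$. It is therefore
integral, of codimension $k$ in the smooth variety $W$. Thus $H^j_Z(W)=0$ for
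$j<2k$, and $a^*:H^{2k}_{\{0\}}(\Aff^k)\to H^{2k}_Z(W)$ is an isomorphism.

It follows that the boundary map $H^{2k-1}(W-Z)\to H^{2k}_Z(W)$ is an isomorphism.
The long exact sequence of the pair gives $\tilde H^j(W)=0$ for $j\leq2k$.
\end{proof}

\begin{prop}\label{prop:example}
The variety $U$ of \ref{num:equation} is obstructed.
\end{prop}
\begin{proof}
The class $\beta$ is a symbol of units on $U$. By \ref{lm:boundary}, it only
remains to verify \ref{prop:motivic}(ii).

Take $T=(W\times(\Aff^M-0)^n)/G$ with $M$ large, where the $i$-th factor of $G$ acts
by $-1$ on the $i$-th copy of $\Aff^M$. This smooth variety maps rationally and
dominantly to $U$. By \ref{lm:connected} and the Serre spectral sequence, the map
\[
 H^*(BG)=\mathbb F_2[c_1,\dots,c_n]\to H^*(T)
\]
is injective in degrees at most $2^n-1$. Over $\CC(T)$, the class $c_i$ becomes
$(x_i)$. So $\gamma=c_1\cdots c_n$ becomes $\beta$.

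The $Q_j$ are derivations, and therefore kill squares. Hence
\[
 Q_{n-2}\cdots Q_0(c_1\cdots c_n)
 =\det\big(c_i^{2^{j}}\big)_{1\leq i\leq n,\ 0\leq j\leq n-1}.
\]
This is a nonzero polynomial of degree $2^n-1$, so it is nonzero in $H^*(T)$.
\end{proof}

\subsection{Theorem and proof}

\begin{thm}\label{thm:main}
Let $X\subset\PP^{N+1}_\CC$ be a hypersurface of degree $d$ and dimension $N\geq3$,
whose coefficients are algebraically independent over $\QQ$. Assume one of the
following:
\begin{enumerate}
\item[(i)] $d\geq2\log_2(N+1)+5$;
\item[(ii)] for some $n\geq2$, we have $N\in\{2^n+n-3,\,2^n+n-2\}$ and
 $d\geq2\lceil n/2\rceil+2$.
\end{enumerate}
Then $X$ has a separating symbol. In particular, its unramified cohomology is not
universally trivial.
\end{thm}
\begin{proof}
We first find a polynomial \eqref{eq:P} of degree at most $d$ in $N+1$ variables.
In case \ref{num:equation}(a), the dimension of $U$ is $2^n+n-3+|S|$, where
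$0\leq|S|\leq2^n$, and $\deg P\leq2n+5$. As $n\geq2$ varies, these intervals cover
all integers $N\geq3$, and $n\leq\log_2(N+1)$. This settles case (i). In case (ii)
we take $\sigma=0$ or $\sigma=y'$, and then $\deg P=2m$.

Let $P_0$ be the homogenization of $P$ in degree $d$, and $P_1$ the equation of
$X$. Let $\cX$ be the hypersurface $P_0+tP_1=0$ over $\CC[[t]]$. It is flat, and
its special fibre contains $U$ as an open subscheme. The coefficients of $P_0+tP_1$
are algebraically independent over $\QQ$, since the leading term in $t$ of a
relation would be a relation for $P_1$. In particular the generic fibre is smooth.
By \ref{prop:example} and \ref{thm:special}, the geometric generic fibre has a
separating symbol.

This fibre and $X$ are both base changes of the generic hypersurface $X'$ over the
algebraic closure $k$ of its field of coefficients. So $X'$ has a separating symbol
$\alpha$ over some extension $F/k$. Let $F'$ be the fraction field of
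$F\otimes_k\CC$, formed with the embedding of $k$ which defines $X$. The map
$H^*(F)\to H^*(F')$ is injective: a class in its kernel vanishes on a dense open
subset of $S_F$, for some smooth $k$-variety $S$, and the points of $S(k)$ are dense
in $S_F$. Hence $\alpha$ still separates two points of $X$ over $F'$.
\end{proof}

\begin{thebibliography}{Sch2}

\bibitem[ACP]{ACP} A. Auel, J.-L. Colliot-Th\'el\`ene and R. Parimala,
\emph{Universal unramified cohomology of cubic fourfolds containing a plane},
in Brauer groups and obstruction problems, Progr. Math. 320, Birkh\"auser, 2017.

\bibitem[AH]{AH} M. Atiyah and F. Hirzebruch,
\emph{Analytic cycles on complex manifolds}, Topology 1 (1962).

\bibitem[AM]{AM} M. Artin and D. Mumford,
\emph{Some elementary examples of unirational varieties which are not rational},
Proc. London Math. Soc. 25 (1972).

\bibitem[BeO]{BeO} O. Benoist and J. C. Ottem,
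\emph{Two coniveau filtrations}, Duke Math. J. 170 (2021).

\bibitem[CL]{CL} J.-L. Colliot-Th\'el\`ene and M. Levine,
\emph{Une version du th\'eor\`eme d'Amer et Brumer pour les z\'ero-cycles},
in Quadratic forms, linear algebraic groups, and cohomology, Springer, 2010.

\bibitem[CP]{CP} J.-L. Colliot-Th\'el\`ene and A. Pirutka,
\emph{Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable},
Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

\bibitem[CT]{CT} J.-L. Colliot-Th\'el\`ene,
\emph{Descente galoisienne sur le second groupe de Chow: mise au point et
applications}, Doc. Math., Extra vol. Merkurjev (2015).

\bibitem[D\'eg]{Deg} F. D\'eglise,
\emph{Modules homotopiques}, Doc. Math. 16 (2011).

\bibitem[EKM]{EKM} R. Elman, N. Karpenko and A. Merkurjev,
\emph{The algebraic and geometric theory of quadratic forms},
Amer. Math. Soc., 2008.

\bibitem[Ful]{Ful} W. Fulton,
\emph{Intersection theory}, second edition, Springer, 1998.

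\bibitem[HI]{HI} D. Hoffmann and O. Izhboldin,
\emph{Embeddability of quadratic forms in Pfister forms}, Indag. Math. 11 (2000).

\bibitem[HKO]{HKO} P. Hu, I. Kriz and K. Ormsby,
\emph{Remarks on motivic homotopy theory over algebraically closed fields},
J. K-Theory 7 (2011).

\bibitem[Hof]{Hof} D. Hoffmann,
\emph{Isotropy of quadratic forms over the function field of a quadric},
Math. Z. 220 (1995).

\bibitem[Kah]{Kah} B. Kahn,
\emph{Torsion order of smooth projective surfaces}, with an appendix by
J.-L. Colliot-Th\'el\`ene, Comment. Math. Helv. 92 (2017).

\bibitem[Mah]{Mah} L. Mah\'e,
\emph{Signatures et composantes connexes}, Math. Ann. 260 (1982).

\bibitem[Mer]{Mer} A. Merkurjev,
\emph{Unramified elements in cycle modules}, J. London Math. Soc. 78 (2008).

\bibitem[OVV]{OVV} D. Orlov, A. Vishik and V. Voevodsky,
\emph{An exact sequence for $K^M_*/2$ with applications to quadratic forms},
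Ann. of Math. 165 (2007).

\bibitem[Ros]{Ros} M. Rost,
\emph{Chow groups with coefficients}, Doc. Math. 1 (1996).

\bibitem[Sch1]{Sch1} S. Schreieder,
\emph{Stably irrational hypersurfaces of small slopes},
J. Amer. Math. Soc. 32 (2019).

\bibitem[Sch2]{Sch2} S. Schreieder,
\emph{Torsion orders of Fano hypersurfaces}, Algebra Number Theory 15 (2021).

\bibitem[Tot]{Tot} B. Totaro,
\emph{Hypersurfaces that are not stably rational}, J. Amer. Math. Soc. 29 (2016).

\bibitem[V1]{V1} V. Voevodsky,
\emph{Motivic cohomology with $\ZZ/2$-coefficients}, Publ. Math. IH\'ES 98 (2003).

\bibitem[V2]{V2} V. Voevodsky,
\emph{Reduced power operations in motivic cohomology},
Publ. Math. IH\'ES 98 (2003).

\bibitem[V3]{V3} V. Voevodsky,
\emph{Motivic Eilenberg--MacLane spaces}, Publ. Math. IH\'ES 112 (2010).

\bibitem[Vis]{Vis} A. Vishik,
\emph{The Balmer spectrum of Voevodsky motives and pure symbols}, preprint.

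\bibitem[Voi1]{Voi1} C. Voisin,
\emph{Unirational threefolds with no universal codimension 2 cycle},
Invent. Math. 201 (2015).

\bibitem[Voi2]{Voi2} C. Voisin,
\emph{On the universal $\CH_0$ group of cubic hypersurfaces},
J. Eur. Math. Soc. 19 (2017).

\end{thebibliography}

\end{document}
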